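\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\newcommand{\Li}{{\rm Li}}

\begin{document}
\title[Relations of finite rank]{Relations of finite rank in the maximal pro-$p$ quotients of absolute Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all leading forms of finite rank of relations in the maximal pro-$p$ Galois group of an arbitrary field containing a primitive $p$-th root of unity. They are exactly the Lie consequences of tame symbols and Hilbert symbols in the same variables. The case of degree one contains the restrictions on $p$-th powers found by Min\'a\v c, Rogelstad and T\^an. The higher degrees give a Freiheitssatz: finitely many generators with no quadratic relation satisfy no nontrivial relation modulo any term of the $p$-descending central series. The Galois group need not be finitely generated. Our tools are valuations and the Galois action on paths in the punctured line.
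\end{abstract}
\maketitle

\section{Introduction}
It is not known which profinite groups are absolute Galois groups, nor which pro-$p$ groups are their maximal pro-$p$ quotients. Let $F$ be a field containing a primitive $p$-th root of unity $\zeta_p$, and let
\[
1\to R\to S\to G_F(p)\to 1
\]
be a minimal presentation of its maximal pro-$p$ Galois group, with $S$ free on $\{x_i\}_{i\in I}$. For $p$-adic fields, $R$ is known by the work of Demushkin, Serre and Labute (see \cite{Lab}). If $p$ is odd, it is normally generated by one word $x_1^{p^s}[x_1,x_2]\cdots[x_{d-1},x_d]$.

Min\'a\v c, Rogelstad and T\^an \cite{MRT} asked how much of this description survives over other fields. Let $x$ be one of the generators and $T$ the closed subgroup generated by the others, and assume $\sqrt{-1}\in F$ if $p=2$. Their Main Theorem says that $R$ contains no element
\begin{equation}\label{eq:MRT}
r=x^{p^lu}s,\qquad l\geq1,\quad p\nmid u,
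\end{equation}
in each of the following cases: (1) $s\in[S,S]T$ and $\zeta_{p^{l+1}}\in F$; (2) $s$ is a product of higher commutators whose innermost brackets do not involve $x$; (3) $s\in T$; (4) $s\in[T,T](S^{(l+2)}\cap[S,S])$. Efrat and Quadrelli \cite{EQ} obtained restrictions of this kind from their Kummerian property. Restrictions on higher commutators as defining relations were found in \cite{CEM}.

Recently Pstr\k{a}gowski \cite{Ps} proved Efrat's Elementary Type Conjecture, which describes $G_F(p)$ when it is finitely generated. By passing to a subgroup, this controls the exact relations among finitely many elements of any $G_F(p)$. It does not control relations with an error term, as in case (4). These have the shape
\begin{equation}\label{eq:approx}
r=w(x_1,\dots,x_d)\,t,\qquad t\in S^{(N)},
\end{equation}
where $t$ may involve infinitely many generators. We treat such relations for all $F$, all words $w$ and all $N$.

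We expand $r-1$ in a Magnus series twisted by the cyclotomic character. A \emph{leading form} of $r$ is a homogeneous part which is less divisible by $p$ than all parts of lower degree, divided by the largest possible power of $p$ and reduced modulo $p$. It has \emph{finite rank} if it lies in $W^{\otimes n}$ for a finite-dimensional subspace $W$ of $S/S^{(2)}$. Our main result, Theorem~\ref{thm:main}, is the following.

\smallskip
\emph{A nonzero tensor in $W^{\otimes n}$ is a leading form of a relation if and only if it lies in the restricted Lie ideal generated, in the free restricted Lie algebra on $W$, by the tame symbols and Hilbert symbols of $F$ which belong to $W\otimes W$.}
\smallskip

Every linear form has finite rank. So the case $n=1$ says that the linear part of a relation vanishes. This is the Kummerian property, and it yields all four cases of \eqref{eq:MRT}. The other degrees exclude relations which pass this test. For example, let $p$ be odd and suppose that two generators $x,y$ do not commute modulo $RS_{(3)}$. Then there is no relation $x^{p^lu}st$ with $t\in S^{(l+2)}$ and $s$ \emph{any} product of powers of $y$ and commutators in $x$ and $y$. More generally, a relation \eqref{eq:approx} with $w\notin S^{(N)}$ forces a quadratic relation among the same $x_1,\dots,x_d$, and one which comes from a valuation or an ordering (Theorem~\ref{thm:frei}). We do not assume $\sqrt{-1}\in F$.

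It also follows that finitely many elements of degree one in the graded group algebra of $G_F(p)$ generate a quadratic algebra (Corollary~\ref{cor:gr}). For finitely generated $G_F(p)$ this consequence should be regarded as known, in view of \cite{Ps}, \cite{MPQT}, \cite{MPPT} and \cite{Bl}. The hypothesis of finite rank cannot be removed from the main result (Remark~\ref{rmk:sharp}).

In place of the radical extensions of \cite{MRT} we use the Galois action on paths in the punctured line, studied by Anderson and Ihara \cite{AI} and Wojtkowiak \cite{Wo}. It produces tensors given by Goncharov's recursion for iterated integrals \cite{Go}. The heart of the paper is Theorem~\ref{thm:span}: over a finite quotient of $F^\times/(F^\times)^p$, these tensors span everything that the Steinberg relation allows. This is an analogue of Goncharov's universality conjecture for multiple polylogarithms (compare \cite{KRS}).

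Several ideas in the construction of valuations have earlier sources. The topology attached to a subgroup of finite index in $F^\times$, Turnwald's use of the Hales--Jewett theorem \cite{Tu}, and the passage to a finest compatible valuation all occur in \cite{Ps}. Our result in degree two, Theorem~\ref{thm:symbols}, is a close relative of \cite[Theorem 2.1]{Ps}, which concerns direct factors of the Milnor ring. Symbols of rank two belong to the theory of rigid elements and commuting pairs \cite{AEJ}, \cite{To}. The study of a field topology through a ring in a saturated extension comes from Prestel and Ziegler \cite{PZ} and, for intersections of valuation rings, from Johnson \cite{Jo}. We do not use the Elementary Type Conjecture.

Section 2 introduces the polylogarithmic tensors. Section 3 shows that a shortage of them produces valuations, and Section 4 proves the spanning theorem. In Section 5 we apply it to relations and collect the conclusions in the Main Theorem.

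\medskip
\noindent{\bf Notation and convention}

We write $S^{(n)}$ for the $p$-descending central series and $S_{(n)}$ for the Zassenhaus filtration. A valuation $v$ has ring $O_v$, maximal ideal $\fm_v$ and residue field $\bar F_v$.

We put $V={\rm Hom}(F^\times,\F_p)$. A \emph{symbol} is a bimultiplicative map $c\colon F^\times\times F^\times\to\F_p$ with $c(z,1-z)=0$ for $z\neq0,1$. It is skew-symmetric and satisfies $c(z,-z)=0$. For a finite-dimensional $W\subseteq V$, let $\Sigma_W$ be the space of symbols in $W\otimes W$. Let $\T(W)$ be the tensor algebra and $Q(W)=\T(W)/(\Sigma_W)$.

In Sections 2--4, $F$ is an infinite field of any characteristic, with no condition on roots of unity. A \emph{pair} $(F,f)$ is such a field with a homomorphism $f$ from $F^\times$ onto a finite $\F_p$-vector space $A$. We put $\varepsilon=f(-1)$, so $2\varepsilon=0$, and we let $W\subseteq V$ be the dual of $A$. The dual of $Q(W)_n$ is a subspace $B_n=B_n(f)$ of $A^{\otimes n}$. Thus $B_2$ is spanned by the tensors $f(z)\otimes f(1-z)$. The shuffle product of tensors is denoted by $\sh$.

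\section{Local symbols and some polylogarithmic tensors}

Let $v$ be a valuation of $F$, possibly trivial. We call the following forms \emph{local symbols}.
\begin{enumerate}
\item[(i)] \emph{Tame symbols}: $\{\chi,\psi\}=\chi\otimes\psi-\psi\otimes\chi+\chi(-1)\psi\otimes\psi$, where $\chi,\psi\in V$, $\chi(1+\fm_v)=0$ and $\psi(O_v^\times)=0$.
\item[(ii)] \emph{Hilbert symbols}: $(a,b)\mapsto(\rho a,\rho b)_K$. Here $K$ is a finite extension of $\Q_p(\zeta_p)$, or $K=\R$ and $p=2$. The field $\bar F_v$ is dense in $K$, the homomorphism $\rho\colon F^\times\to K^\times/(K^\times)^p$ extends the residue map on $O_v^\times$, and $(\ ,\ )_K$ is the $p$-th Hilbert symbol, written additively.
\end{enumerate}
The next lemma shows that they are symbols. Given a pair, call $v$ \emph{compatible} if $f(1+\fm_v)=0$. Then $f$ induces $\bar f\colon\bar F_v^\times\to\bar A=f(O_v^\times)$. Let $W_0\subseteq W$ be the annihilator of $\bar A$. A choice of projection $A\to\bar A$ identifies the dual $\bar W$ of $\bar A$ with a complement of $W_0$. Let $\bar\Sigma\subseteq\bar W\otimes\bar W$ be the space of symbols of $\bar F_v$ there.

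\begin{lem}\label{lem:tame}
If $v$ is compatible, then $\Sigma_W$ is spanned by $\bar\Sigma$ and the $\{\chi,\psi\}$ with $\chi\in W$, $\psi\in W_0$.
\end{lem}
\begin{proof}
The tensor $f(z)\otimes f(1-z)$ vanishes if $z$ or $1-z$ is in $\fm_v$, and equals $f(z)\otimes f(-z)$ if $z\notin O_v$. Hence $B_2$ is spanned by the $\bar f(z)\otimes\bar f(1-z)$ and the $\alpha\otimes(\alpha+\varepsilon)$, $\alpha\in A$. The listed forms vanish on these tensors.

Conversely, the component in $\bar W\otimes\bar W$ of $c\in\Sigma_W$ lies in $\bar\Sigma$. After subtracting it and suitable $\{\chi,\psi\}$ with $\chi\in\bar W$, we have $c\in W_0\otimes W_0$ by skew-symmetry. Since $\varepsilon\in\bar A$, the form $c$ is now alternating. So it is a sum of forms $\{\psi,\psi'\}$ with $\psi,\psi'\in W_0$.
\end{proof}

Let $Z\subset F$ be finite, and consider the free algebra $\F_p\langle e_a\mid a\in Z\rangle$. For a word $w=a_1\cdots a_n$ with letters in $Z$ put $e_w=e_{a_1}\cdots e_{a_n}$. For $\chi\in V$ and $c\in F$ put $h_c=\sum_{a\in Z,\,a\neq c}\chi(c-a)e_a$. Define a derivation $\partial_\chi$ and, for $b,t\in F\setminus Z$, an operator $N_\chi=N_\chi^{b,t}$ by
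\[
\partial_\chi(e_a)=e_ah_a-h_ae_a+\chi(-1)e_a^2,\qquad N_\chi(m)=\partial_\chi(m)+h_bm-mh_t.
\]
Let $P(b;w;t)\in A^{\otimes n}$ be the tensor whose value on $\chi_1\otimes\cdots\otimes\chi_n\in W^{\otimes n}$ is the coefficient of $e_w$ in $N_{\chi_1}\cdots N_{\chi_n}(1)$. We denote by $H_n=H_n(f)$ the span of all these tensors of degree $n$.

A \emph{run} of $w$ is a maximal block $a^k$ of equal letters. Let $a'$ and $a''$ be its left and right neighbours in $bwt$, and let $w^-$ be $w$ with this run shortened by one letter. The definition gives $P(b;\emptyset;t)=1$ and
\begin{equation}\label{eq:rec}
P(b;w;t)=\sum_{\text{runs}}\Bigl(f\Bigl(\frac{a'-a}{a''-a}\Bigr)+(k-1)\varepsilon\Bigr)\otimes P(b;w^-;t).
\end{equation}
Write $b\sim b'$ if $b,b'\notin Z$ and $f(b-a)=f(b'-a)$ for all $a\in Z$. This relation has finitely many classes. By \eqref{eq:rec}, $P(b;w;t)$ depends on the endpoints only through their classes, and it does not change when $Z$ is enlarged. It is invariant under affine transformations of $F$, and reversing $bwt$ multiplies it by $(-1)^n$. It vanishes if $b=t$ and $n\geq1$.

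Take $b\neq1$ with $f(b)=0$, the word $w=0101\cdots$ of length $n$, and $t=z\neq0,1$. Only the last run contributes to \eqref{eq:rec}, and we find
\begin{equation}\label{eq:alt}
\Theta_n(z):=\cdots\otimes f(1-z)\otimes f(z)\otimes f(1-z)\otimes f(z)\in H_n.
\end{equation}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item For $c\notin Z$ one has $P(b;w;t)=\sum_{w=w'w''}P(b;w';c)\sh P(c;w'';t)$.
\item $P(b;w;t)\sh P(b;w';t)$ is the sum of the $P(b;w'';t)$ over the shuffles $w''$ of $w$ and $w'$. Hence $H_i\sh H_j\subseteq H_{i+j}$.
\item $H_n\subseteq B_n$, with equality for $n\leq2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Iterate the identity $N^{b,t}_\chi(mm')=N_\chi^{b,c}(m)m'+mN_\chi^{c,t}(m')$, starting from $1=1\cdot1$.

(2) Let $\Delta$ be the coproduct with all $e_a$ primitive. Then $h_c$ and $\partial_\chi(e_a)$ are primitive, because $\chi(-1)=0$ unless $p=2$. Hence $\Delta N_\chi=(N_\chi\otimes1+1\otimes N_\chi)\Delta$, which gives the formula. The inclusion follows since distinct endpoints can be moved to $0,1$.

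(3) By \eqref{eq:rec} and induction, it suffices to show that contracting the first two factors of $P(a_0;a_1\cdots a_n;a_{n+1})$ with $c\in\Sigma_W$ gives zero. Suppose first that all $a_i$ are distinct. The two orders of deleting a given pair of non-adjacent letters cancel by skew-symmetry. Two adjacent letters may be taken to be $0,1$, with neighbours $a,d$. The two orders then give the coefficient
\[
c\Bigl(a,\frac{1-a}{1-d}\Bigr)+c\Bigl(\frac1{1-d},\frac ad\Bigr)=c(a,1-a)+c(1-d,d)=0.
\]
In general, extend $f$ to $F((y))$ by leading coefficients. By Lemma~\ref{lem:tame}, $c$ remains a symbol. Replace $a_i$ by $\tilde a_i=a_i+y^{n+2-i}$. For $i<j$ the value $f(\tilde a_j-\tilde a_i)$ is $f(a_j-a_i)$ if $a_i\neq a_j$, and is $0$ otherwise. So the coefficients of the perturbed letters of a run add up to the coefficient of that run in \eqref{eq:rec}. The same holds for subwords. Hence the tensor is unchanged, and we are in the first case. Equality for $n\le2$ follows from \eqref{eq:alt}.
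\end{proof}

\begin{lem}\label{lem:edge}
Let $w$ be a word of length $n-1$ in $Z$. Suppose that $b\sim b'$, $t\sim t'$, $b\neq t$ and $b'\neq t'$. Suppose also that $f(a_0-b)=f(a_0-b')$ for some $a_0\notin Z\cup\{b,b'\}$. Then
\[
P(b;w;t)\otimes f\Bigl(\frac{t'-b'}{t-b}\Bigr)\in H_n.
\]
\end{lem}
\begin{proof}
Expand $P(a_0;bw;t)-P(a_0;b'w;t')$ completely by \eqref{eq:rec}. Corresponding terms agree unless the letter $b$, respectively $b'$, is deleted last. The remaining terms add up to the displayed tensor.
\end{proof}

Let $E\subseteq F\setminus\{0,1\}$. For distinct $b,t\notin Z$, call $(b,t)$ an \emph{$E$-step} if $(a-t)/(b-t)\in E$ for all $a\in Z$. Two points are \emph{connected} if they are equivalent under the equivalence relation generated by $\sim$ and the $E$-steps.

\begin{lem}\label{lem:conn}
Suppose that for each nonempty finite $Z$, any two points of $F\setminus Z$ are connected. Then each $H_n$ is spanned by the $P(1;w;0)$ with all letters in $E$.
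\end{lem}
\begin{proof}
By Lemma~\ref{lem:basic}(1) and reversal, each $P(b;w;t)$ is a linear combination of shuffle products of tensors whose endpoints form $E$-steps. Move each step to $(1,0)$ by an affine map and apply Lemma~\ref{lem:basic}(2).
\end{proof}

\section{Reduced pairs and valuations}

Fix $n\geq2$. We call a pair \emph{$n$-reduced} if $A\neq0$ and no nonzero $\alpha\in A$ satisfies $H_{n-1}\otimes\alpha\subseteq H_n$. For a finite set $\Omega\subset F^\times$ put
\[
U_\Omega=\{s\in F\mid 1-s\omega\in\ker f\text{ for all }\omega\in\Omega\},\qquad U_1=U_{\{1\}}.
\]
The family of these sets is closed under finite intersections and under multiplication by elements of $F^\times$.

\begin{lem}\label{lem:HJ}
For each $\Omega\neq\emptyset$ there are finite sets $Y\subset F$ and $C\subset F^\times$ with the following property. For every $z\in F$ there are $y\in Y\setminus\{z\}$ and $\lambda\in C$ with $\lambda/(z-y)\in U_\Omega$. In particular $U_\Omega\neq\{0\}$.
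\end{lem}
\begin{proof}
Choose $\lambda_1,\dots,\lambda_m\in F$ with all nonempty subsums nonzero. Colour $(\omega_i)\in(\Omega\cup\{0\})^m$ by $f(z-\sum\lambda_i\omega_i)$, using one extra colour when the argument is zero. If $m$ is large in terms of $|\Omega|$ and $|A|$, the Hales--Jewett theorem \cite{HJ} gives a monochromatic combinatorial line. So there are $y\in\sum_i\lambda_i(\Omega\cup\{0\})$ and a nonempty subsum $\lambda$ such that the elements $z-y-\lambda\omega$, $\omega\in\Omega\cup\{0\}$, have one colour. They are distinct, so none is zero. Now divide by $z-y$.
\end{proof}

A \emph{V-topology} is the topology of a nontrivial valuation or absolute value. We use two standard facts. First, V-topologies are exactly the non-discrete Hausdorff field topologies in which every neighbourhood $U$ of $0$ admits a neighbourhood $U'$ such that $ab\in U'$ implies $a\in U$ or $b\in U$ \cite[Appendix B]{EP}. Second, for distinct V-topologies $\tau_1,\dots,\tau_k$, the diagonal is dense in $\prod(F,\tau_i)$ \cite[\S4]{PZ}.

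\begin{prop}\label{prop:cont}
If $(F,f)$ is $n$-reduced, then $f$ is continuous for the join of finitely many V-topologies.
\end{prop}
\begin{proof}
{\bf Claim 1:} {\it $U_\Omega U_\Omega\subseteq U_1$ for some $\Omega\ni1$.}

Choose finitely many tensors $P(0;w;1)$ spanning $H_{n-1}$. Let $Z\subset F\setminus\{0,1\}$ consist of their letters and one further point $a_0$. As the pair is $n$-reduced, Lemma~\ref{lem:edge} shows that
\begin{equation}\label{eq:rigid}
b\sim0,\quad t\sim1,\quad b\neq t\quad\Longrightarrow\quad f(t-b)=0.
\end{equation}
Let $\Omega$ be closed under inversion and contain $1$, an element outside $\ker f$, and $\omega_a=1-1/a$ for all $a\in Z$. Let $s,s'\in U_\Omega$. If $ss'=1$, then $-s\omega=(1-s\omega)/(1-s'/\omega)\in\ker f$ for all $\omega\in\Omega$, which is impossible. Put $b=s/(s-1)$ and $t=1/(1-s')$. Then
\[
\frac{b-a}{-a}=\frac{1-s\omega_a}{1-s},\qquad \frac{t-a}{1-a}=\frac{1-s'/\omega_a}{1-s'},\qquad t-b=\frac{1-ss'}{(1-s)(1-s')}.
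\]
So \eqref{eq:rigid} gives $ss'\in U_1$.

\smallskip
{\bf Claim 2:} {\it $U_{\Omega'}+U_{\Omega'}\subseteq U_1$ for some $\Omega'$.}

Fix $0\neq c\in U_\Omega$. Let $s,s'$ belong to $U_1\cap cU_\Omega\cap\bigcap_{\omega\in\Omega}(1-c\omega)U_1$. The identity
\[
1-\frac{c\omega}{1-s}=\frac{1-c\omega}{1-s}\Bigl(1-\frac s{1-c\omega}\Bigr)
\]
shows that $c/(1-s)\in U_\Omega$. Hence $s'/(1-s)\in U_1$ by Claim 1, and so $1-s-s'\in\ker f$.

\smallskip
Call $E\subseteq F$ \emph{bounded} if $EU_\Lambda\subseteq U_1$ for some finite $\Lambda$. Then $EU_{\Lambda\Lambda'}\subseteq U_{\Lambda'}$ for all $\Lambda'$. Finite sets and $U_\Omega$ are bounded. Finite unions and products of bounded sets are bounded, and so are sums, by Claim 2.

Consider the two-sorted structure formed by the field $F$ and its power set, with the membership relation. Take a $\kappa$-saturated elementary extension with $\kappa>2^{|F|}$. Denote its field by ${}^*F$, and call the subsets given by its second sort \emph{internal}. The union $\mathcal R$ of the sets ${}^*E$, for $E$ bounded, is a subring containing $F$. By Lemma~\ref{lem:HJ} there is a finite $Y\subset F$ such that
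\begin{equation}\label{eq:Y}
\text{for each $z\in{}^*F$ there is $y\in Y\setminus\{z\}$ with $1/(z-y)\in\mathcal R$.}
\end{equation}
By saturation there is $\epsilon\neq0$ in all ${}^*U_\Lambda$. Then $\epsilon\in\mathcal R$ and $\epsilon\mathcal R\subseteq{}^*U_1$. As $1\notin U_1$, the ring $\mathcal R$ is not a field.

By \eqref{eq:Y} and the Chinese remainder theorem, $\mathcal R$ has fewer than $|Y|$ maximal ideals, say $\fp_1,\dots,\fp_k$. Each $O_i=\mathcal R_{\fp_i}$ is a nontrivial valuation ring of ${}^*F$. Indeed, let $u=1/(z-y)\in\mathcal R$. If $u\notin\fp_i$ then $z\in O_i$, and otherwise $1/z=u/(1+yu)\in O_i$.

Choose $e_i\in\fp_i$ outside the other maximal ideals. Every element of $\mathcal R\setminus\fp_i$ is comaximal with $e_i$, so $O_i=\{a/(1-e_ib)\mid a,b\in\mathcal R\}$. This is a directed union of fewer than $\kappa$ internal sets. These sets and their inverses cover ${}^*F$. By saturation there is an internal $D_i\subseteq O_i$ which, together with the inverses of its nonzero elements, covers ${}^*F$. Then $D_i$ contains the maximal ideal of $O_i$.

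Thus, for each $i$, the nonzero multiples of $D_i$ form a basis at $0$ of a V-topology, and $\epsilon\bigcap_iD_i\subseteq\epsilon\mathcal R\subseteq{}^*U_1$. By the characterization recalled above, the existence of $D_1,\dots,D_k$ and $\epsilon\neq0$ with these two properties is a first-order statement. So it holds for $F$, and $\ker f$ is open in the join of the resulting topologies.
\end{proof}

Suppose that $f$ is continuous for the join of $\tau_1$ and $\tau_2$, which are themselves joins of two disjoint nonempty finite families of V-topologies. By density, $f$ extends to $(F^\times,\tau_1)\times(F^\times,\tau_2)$. Hence $f=f_1+f_2$ with $f_i$ continuous for $\tau_i$. Let $A_i$ be the image of $f_i$ and $W_i$ its dual. The map $\tilde f=(f_1,f_2)$ is onto $A_1\oplus A_2$. Let $M_n$ be the direct sum of the spaces
\begin{equation}\label{eq:pattern}
B_{n_m}(f_{i_m})\otimes\cdots\otimes B_{n_1}(f_{i_1}),\qquad n_j\geq1,\quad\textstyle\sum n_j=n,\quad i_j\neq i_{j+1},
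\end{equation}
with $m\geq2$.

\begin{prop}\label{prop:free}
Assume that $H_j(f_i)=B_j(f_i)$ for $j<n$ and $i=1,2$. Then
\begin{equation}\label{eq:free}
H_n(f_1)\oplus H_n(f_2)\oplus M_n\subseteq H_n(\tilde f)\subseteq B_n(\tilde f)\subseteq B_n(f_1)\oplus B_n(f_2)\oplus M_n.
\end{equation}
If $(F,f)$ is $n$-reduced, then $A=A_1\oplus A_2$, so that $f=\tilde f$.
\end{prop}
\begin{proof}
The last inclusion holds in every degree, because the elements of $\Sigma_{W_1}$ and $\Sigma_{W_2}$ are symbols for $\tilde f$. We prove the first.

Lemma~\ref{lem:conn} applies to $f_i$ and $E_i=\{a\neq0,1\mid f_i(1-a)=0\}$, since $(b,t)$ is an $E_i$-step whenever $1/b$ is $\tau_i$-small enough. Take alternating types $i_1,\dots,i_m$ and words $w_j$ of length $n_j$ in $E_{i_j}$. Let $Z_i$ be the set of letters of the words of type $i$. Choose an injection $\sigma_i\colon Z_1\sqcup Z_2\to F\setminus\{0,1\}$ as follows. It is the identity on $Z_i$. It sends the other letters to $p$-th powers $c$ which are so $\tau_i$-large that $f_i(1-a/c)=0$ for $a\in Z_i\cup\{1\}$. By approximation, place the letters in $F$ so that they are $\tau_i$-close to their images under $\sigma_i$, for both $i$.

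For $\chi\in W_i$ we now have $\chi\bigl((c-a)/(1-a)\bigr)=0$ if $a,c$ are letters of different types, and also if $c=0$ and $a$ is not of type $i$. Write
\[
N_\chi^{1,0}(u)=\partial'_\chi(u)+u(h_1-h_0),\qquad \partial'_\chi(e_c)=[e_c,h_c-h_1]+\chi(-1)e_c^2,
\]
where $\partial'_\chi=\partial_\chi+[h_1,\,\cdot\,]$ is a derivation. We see that each term of $N_\chi^{1,0}$ either replaces a letter by two letters of its own type, or appends a letter of type $i$.

Apply to $1$ a sequence of $n$ such operators. Let $l_1,l_2,\dots$ be the lengths of its maximal blocks of one type, in order of application. Suppose that $e_{w_1\cdots w_m}$ occurs in the result. Its $m$ syllables are begun in order, the $j$-th by an operator of type $i_j$. So there are at least $m$ blocks. If there are exactly $m$, the first $j$ blocks contribute only to the first $j$ syllables, whence $l_1+\dots+l_j\leq n_1+\dots+n_j$. If equality always holds, the $j$-th block builds exactly $w_j$. Therefore
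\[
P_{\tilde f}(1;w_1\cdots w_m;0)=P_{f_{i_m}}(1;w_m;0)\otimes\cdots\otimes P_{f_{i_1}}(1;w_1;0)+\cdots.
\]
The omitted terms lie in summands \eqref{eq:pattern} with more factors, or with $m$ factors and smaller partial sums. For $m\geq2$ the main terms span \eqref{eq:pattern}, by hypothesis. Induction along this ordering gives $M_n\subseteq H_n(\tilde f)$. The case $m=1$ then gives $H_n(f_i)\subseteq H_n(\tilde f)$.

Finally let $\alpha\in A_1\cap A_2$. The sum map $A_1\oplus A_2\to A$ sends $H_j(\tilde f)$ onto $H_j(f)$. An element of $H_{n-1}(\tilde f)$ is a sum of elements of spaces \eqref{eq:pattern} of degree $n-1$, with $m\geq1$. Tensor each with $\alpha$, regarded in $A_i$ for $i\neq i_1$. The result lies in $M_n$. Hence $H_{n-1}(f)\otimes\alpha\subseteq H_n(f)$, and $\alpha=0$ if the pair is $n$-reduced.
\end{proof}

\begin{prop}\label{prop:wild}
Suppose that $f$ is continuous for a non-archimedean absolute value and is nonzero on the principal units. If $(F,f)$ is $n$-reduced, then the absolute value is discrete with finite residue field.
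\end{prop}
\begin{proof}
Suppose not. We first enlarge $F$. Fix a non-principal ultrafilter on the natural numbers, and let $F'$ be the valued field of bounded sequences modulo those with limit $0$. By continuity, $f((z_i))=\lim f(z_i)$ is well defined on $F'^\times$. Any finite configuration in $F'$ has the same values $f(a-b)$ as some configuration in $F$. So the spaces $H_j$ do not change.

The residue field $k$ of $F'$ is infinite. Indeed, it contains that of $F$, and if $|F^\times|$ is dense, a sequence $(u_i)$ with $|u_i|<1$ and $|u_i|\to1$ has pairwise incongruent powers. Moreover, the positive number $\inf\{|s|:|s|<1,\ f(1-s)\neq0\}$ is the same for both fields and is attained in $F'$. So we may assume that $k$ is infinite, and that there is $\delta$ with
\[
0<|\delta|<1,\qquad f(1-\delta)\neq0,\qquad f(1-s)=0\ \text{ for }|s|<|\delta|.
\]
Then $\mu(\bar u)=f(1+\delta u)$ defines an additive map $\mu\colon k\to A$.

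Let $E=\{a\neq0,1,\delta\mid f(a-\delta)=f(a)\}$. Then $(b,t)$ is an $E$-step exactly when $t+\delta(b-t)\sim t$. We verify the hypothesis of Lemma~\ref{lem:conn}. By a \emph{ball} we mean a closed ball which meets $Z$ and has radius in $|F^\times|$. A point \emph{lies at} a ball $D$ if it belongs to a residue class of $D$ containing no letter. Each $t\notin Z$ lies at one ball.

\smallskip
{\bf Claim 1:} {\it Points $t_1,t_2$ at the same ball are connected.}

We may assume that the ball is the valuation ring $O$. For $t$ at $O$ put
\[
X_t=\{u\in k\mid\mu(u/(\bar t-\bar a))=0\text{ for all }a\in Z\cap O\}.
\]
This subgroup has finite index. If $b\neq t$ lies at $O$ and $\bar b\in\bar t+X_t$, then $(b,t)$ is an $E$-step. The group ${\rm Hom}(k,\F_p)$ is a $k$-vector space, and the annihilator of $X_t$ in it is the finite set
\[
X_t^\perp=\Bigl\{\sum_{a\in Z\cap O}(\bar t-\bar a)^{-1}\cdot(\chi_a\circ\mu)\Bigm|\chi_a\in W\Bigr\}.
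\]
A given $\eta\neq0$ lies in $X_t^\perp$ for only finitely many $\bar t$. To see this, apply a $k$-linear form with value $1$ at $\eta$. For each of the finitely many families $(\chi_a)$, a rational function of $\bar t$ vanishing at infinity must take the value $1$.

So we can choose $t$ at $O$ with $X_t^\perp\cap X_{t_i}^\perp=0$ for $i=1,2$. Then $X_t+X_{t_i}=k$, and $(\bar t+X_t)\cap(\bar t_i+X_{t_i})$ is a coset of an infinite group. Hence there is $b_i$ at $O$ such that $(b_i,t)$ and $(b_i,t_i)$ are $E$-steps.

\smallskip
{\bf Claim 2:} {\it Let $D\subset D'$ be balls with radii $\varrho<\varrho'\leq\varrho/|\delta|$. Then some point at $D$ is connected to some point at $D'$.}

Take $t_0$ at $D$ and $|\lambda|=\varrho'$. As $u$ runs through representatives of $k$, almost all points $t_0+\delta\lambda u$ lie at $D$. Infinitely many of them are in one class for $\sim$. Fix one such point $t$. For almost all the others $t'$, the point $b=t+(t'-t)/\delta$ lies at $D'$, and $(b,t)$ is an $E$-step.

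\smallskip
Any two balls lie in a common ball, which is reached from each by finitely many inclusions as in Claim 2. So all points are connected, and $H_{n-1}$ is spanned by the $P(1;w;0)$ with letters in $E$. Lemma~\ref{lem:edge}, with $b=b'=1$, $t=0$ and $t'=\delta$, gives $H_{n-1}\otimes f(1-\delta)\subseteq H_n$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:tri}
Assume that $H_j=B_j$ for all pairs and all $j<n$. For an $n$-reduced pair, one of the following holds.
\begin{enumerate}
\item[(a)] $A=A_1\oplus A_2$ with both summands nonzero, and \eqref{eq:free} holds with $\tilde f=f$.
\item[(b)] There is a nontrivial compatible valuation.
\item[(c)] $F$ is dense in a local field $K$ for whose topology $f$ is continuous. Either $K$ has residue characteristic $p$, or $K=\R$, $p=2$ and $f$ is the sign.
\end{enumerate}
\end{cor}
\begin{proof}
Take as few topologies as possible in Proposition~\ref{prop:cont}. If there are at least two, Proposition~\ref{prop:free} gives (a). So suppose there is one. If it is archimedean, $f$ extends continuously to $\R^\times$ or $\mathbb C^\times$, and (c) holds.

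Otherwise $f(1+\mathfrak a)=0$ for a nonzero proper ideal $\mathfrak a$ of a valuation ring. If this ring has no smallest nonzero prime, then $\mathfrak a$ contains a nonzero prime, and localizing there gives (b). If it has one, the topology comes from an absolute value. If (b) fails, the completion $K$ is a local field by Proposition~\ref{prop:wild}. Its residue characteristic is $p$, since otherwise its principal units are $p$-th powers.
\end{proof}

\section{The span of the polylogarithmic tensors}

\begin{prop}\label{prop:local}
In case {\rm(c)} of Corollary~\ref{cor:tri}, one has $H_n=B_n$ for all $n$. The space $\Sigma_W$ is zero or is spanned by the Hilbert symbol of $K$.
\end{prop}
\begin{proof}
For $K=\R$ the Hilbert symbol spans $W\otimes W$, and $B_n=0$ for $n\geq2$. Let $K$ be non-archimedean, with normalized valuation $v$, unit filtration $U^i$ and uniformizer $\pi\in F$. We first treat $A=K^\times/(K^\times)^pU^m$ with $m$ large.

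Choose a basis of $A$ adapted to the subspaces $A^i=f(U^i)$. It consists of $\varpi=f(\pi)$, of \emph{level} $0$, and of elements $f(1-z)$, $z\in F$, of level $v(z)>0$. All units of $K$ map to $A^1$. By the structure of principal units \cite[Chapter I, \S\S5--6]{FV}, the positive levels are prime to $p$, with one exception. If $K$ has characteristic $0$ and contains $\zeta_p$, there is exactly one basis element $\beta_*$ of level $pv(p)/(p-1)$. The level of a monomial in the basis is the sum of the levels of its factors. Its \emph{depth} is the number of factors other than $\varpi$.

Let $z_1,\dots,z_d\in F^\times$ have positive value, and let $k_j\geq0$. Put $b_j=(z_j\cdots z_d)^{-1}$. Choose $a_0\neq0$ so small that $f(1-a_0/b_j)=0$ for all $j$, and put
\[
\Li(z_1,k_1;\dots;z_d,k_d)=P(a_0;\,b_10^{k_1}\cdots b_d0^{k_d};\,1).
\]
In \eqref{eq:rec} for this tensor there are three kinds of terms.
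\begin{itemize}
\item The letter $b_1$ contributes $-f(1-z_1)\otimes\Li(z_2,k_2;\dots)$ if $k_1=0$, and nothing otherwise.
\item The $j$-th run of zeros lowers $k_j$ by one. Its coefficient is $-v(z_j)\varpi$ modulo $A^1$.
\item The letter $b_j$, $j>1$, replaces $z_{j-1},k_{j-1};z_j,k_j$ by $z_{j-1}z_j,\,k_{j-1}+k_j$.
\end{itemize}
By induction, all monomials of $\Li$ have level at least $\ell=\sum v(z_j)$, and those of level $\ell$ have depth at most $d$. Those of level $\ell$ and depth $d$ arise from the first two kinds of terms only.

Now let the $\beta_j=f(1-z_j)$ be basis elements. The monomials of level $\ell$ and depth $d$ are then of the form $\varpi^{m_1}\beta_1\cdots\varpi^{m_d}\beta_d$, with $m_1+\dots+m_j\geq k_1+\dots+k_j$ for all $j$. The one with all $m_j=k_j$ has coefficient $\pm\prod v(z_j)^{k_j}$. Also $\Theta_k(1/\pi)$ equals $\pm\varpi^k$ plus monomials of positive level.

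Order monomials by increasing level, then by decreasing depth, then lexicographically by the exponents of $\varpi$. If $p\nmid\prod v(z_j)^{k_j}$, the element $\Li\sh\Theta_k(1/\pi)$ has the unique smallest monomial
\[
\varpi^{k_1}\beta_1\cdots\varpi^{k_d}\beta_d\varpi^k.
\]
Hence $\dim H_n$ is at least the number $q_n$ of monomials of degree $n$ not containing the block $\varpi\beta_*$. If there is no $\beta_*$, then $H_n=A^{\otimes n}$. The same then holds for every quotient of $A$, and we are done.

Otherwise put $\nu=\dim A\geq3$. Then $q_{n+1}=\nu q_n-q_{n-1}$. The Hilbert symbol is a nondegenerate element $c=\sum\chi_i\otimes\psi_i$ of $\Sigma_W$, where $(\chi_i)$ and $(\psi_i)$ are bases of $W$. Let $Q'=\T(W)/(c)$. The sequence
\[
Q'_{n-1}\longrightarrow W\otimes Q'_n\longrightarrow Q'_{n+1}\longrightarrow0,\qquad u\mapsto\textstyle\sum\chi_i\otimes\psi_iu,
\]
is exact. We claim that $W'\otimes Q'_n\to Q'_{n+1}$ is injective for every proper subspace $W'$. This is clear for $n=0$. If the image of $u$ lies in $W'\otimes Q'_n$, then $\psi u=0$ for some $0\neq\psi\in W$. So $u=0$ by induction, applied to the line $\F_p\psi$.

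It follows that the first map is injective as well, so $\dim Q'_n=q_n$. Since $q_n\leq\dim H_n\leq\dim B_n\leq\dim Q'_n$, the annihilator of $H_n$ is exactly $(c)_n$. This proves the assertions for $A$. For a proper quotient $A'$ with dual $W'$, the claim gives $\T(W')\cap(c)=0$. Hence $H_n$ maps onto $A'^{\otimes n}$. Every continuous $f$ is one of these quotients or $A$ itself.
\end{proof}

\begin{thm}\label{thm:span}
For every pair and every $n$, one has $H_n=B_n$.
\end{thm}
\begin{proof}
The skew-symmetric tensors form the degree two part of the free restricted Lie algebra on $W$, also for $p=2$. So $Q=Q(W)$ is the restricted enveloping algebra of the restricted Lie algebra $L$ with generators $W$ and relations $\Sigma_W$. We use two consequences of the Poincar\'e--Birkhoff--Witt theorem (see \cite[\S6]{MM}). The space of primitive elements of $Q$ is $L$, and $L\cap QL'=L'$ for each restricted subalgebra $L'$.

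Take a counterexample with $n$ minimal, and then with $\dim A$ minimal. Let $0\neq\phi\in Q_n$ annihilate $H_n$. For $0<i<n$ it annihilates $B_i\sh B_{n-i}=H_i\sh H_{n-i}$. Hence $\phi$ is primitive, that is, $\phi\in L$.

We claim that the pair is $n$-reduced. Suppose that $H_{n-1}\otimes\alpha\subseteq H_n$ with $\alpha\neq0$, and put $W'=\alpha^\perp$. The annihilator of $Q_{n-1}W'$ in $B_n$ is contained in $B_{n-1}\otimes\alpha\subseteq H_n$. So $\phi\in L\cap QW'$, and $\phi$ is represented by a tensor in $W'^{\otimes n}$. This tensor annihilates the space $H_n$ of the quotient $A/\F_p\alpha$. By minimality it lies in $(\Sigma_{W'})$, so $\phi=0$. This proves the claim.

Case (a) of Corollary~\ref{cor:tri} is impossible by minimality and \eqref{eq:free}. Case (c) is impossible by Proposition~\ref{prop:local}. Thus \emph{every minimal counterexample has a nontrivial compatible valuation}.

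The intersection of a chain of valuation rings has as maximal ideal the union of their maximal ideals. So by Zorn's lemma there is a compatible $v$ with $O_v$ minimal. Then $\bar f$ has no nontrivial compatible valuation, since composing one with $v$ would give a smaller ring. Hence $H_n(\bar f)=B_n(\bar f)$ if $\bar F_v$ is infinite.

By Lemma~\ref{lem:tame}, $[\chi,\psi]=\chi(-1)\psi^2$ in $Q$ for $\chi\in W$ and $\psi\in W_0$. So the elements of $W_0$ commute, and their $p^j$-th powers, $j\geq0$, span a restricted ideal of $L$. Therefore $\phi=\bar\phi+\psi^n$, with $\bar\phi\in\bar W^{\otimes n}$ and $\psi\in W_0$. The term $\psi^n$ vanishes on $\bar A^{\otimes n}$.

If $\bar F_v$ is infinite, lifting points shows that $H_n(\bar f)\subseteq H_n(f)$. So $\bar\phi$ annihilates $B_n(\bar f)$, lies in $(\bar\Sigma)$, and is zero in $Q$. If $\bar F_v$ is finite, then $\bar W=\F_p\chi$ and $\bar\phi=\lambda\chi^n$. Either $\chi\otimes\chi\in\bar\Sigma$, or there is $z$ with $z$ and $1-z$ units and $\chi(z)\chi(1-z)\neq0$. In the second case, evaluation on $\Theta_n(z)$ gives $\lambda=0$. In all cases $\phi=\psi^n$, with $\psi\neq0$.

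Choose $z\notin O_v$ with $\psi(z)\neq0$. Then $\psi(1-z)=\psi(z)$, so $\phi$ does not vanish on $\Theta_n(z)$. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:symbols}
For every pair, $\Sigma_W$ is spanned by the local symbols which it contains.
\end{thm}
\begin{proof}
We use induction on $\dim A$, the case $A=0$ being trivial. Suppose first that there is no nontrivial compatible valuation. If the pair is not $2$-reduced, then $\Sigma_W=\Sigma_{W'}$ for a hyperplane $W'$. Otherwise Corollary~\ref{cor:tri} applies with $n=2$. In case (a), \eqref{eq:free} gives $\Sigma_W=\Sigma_{W_1}\oplus\Sigma_{W_2}$. Case (c) is covered by Proposition~\ref{prop:local}.

In general take a compatible $v$ with $O_v$ minimal. If $\bar F_v$ is infinite, $\bar\Sigma$ is spanned by local symbols of $\bar F_v$, by the first case or by induction. If $\bar F_v$ is finite, then $\bar\Sigma=0$ because $K_2(\bar F_v)=0$. Under $F^\times\to A\to\bar A$, a local symbol in $\bar\Sigma$ pulls back to a local symbol for the composite valuation. Now apply Lemma~\ref{lem:tame}.
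\end{proof}

\section{Relations of finite rank in $G_F(p)$}

From now on $F$ contains $\zeta_p$, and $G=G_F(p)=S/R$ is a minimal presentation. If $F$ is finite, then $R=1$ and all symbols vanish, so in the proofs we assume that $F$ is infinite. Kummer theory identifies $S/S^{(2)}$ with $V$. The image $\bar g$ of $g$ is given by $g(\sqrt[p]a)=\zeta_p^{\bar g(a)}\sqrt[p]a$. Let $\theta\colon S\to1+p\Z_p$ be the cyclotomic character.

Let $\Lambda=\Z_p[[S]]$, with maximal ideal $\fm$. Powers of ideals are understood to be closed. For $\bi=(i_1,\dots,i_n)$ put $|\bi|=n$ and
\[
m_\bi=\bigl(x_{i_1}-\theta(x_{i_1})^{n-1}\bigr)\cdots\bigl(x_{i_{n-1}}-\theta(x_{i_{n-1}})\bigr)\bigl(x_{i_n}-1\bigr).
\]
Modulo $p$ these are the Magnus monomials. Hence each $\lambda\in\Lambda$ has a unique expansion $\lambda=\sum c_\bi(\lambda)m_\bi$ with coefficients in $\Z_p$. The elements $p^km_\bi$ with $k+|\bi|=N$ form a topological basis of $\fm^N/\fm^{N+1}$, because they differ from the untwisted ones by a unitriangular change. Therefore
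\begin{equation}\label{eq:madic}
\lambda\in\fm^N\iff v_p(c_\bi(\lambda))\geq N-|\bi|\ \text{ for all }\bi.
\end{equation}

Suppose that $p^{k+1}\mid c_\bi(\lambda)$ for $|\bi|<n$, and that $p^k\mid c_\bi(\lambda)$ for $|\bi|=n$. Let $\phi_\bi\in\F_p$ be the class of $p^{-k}c_\bi(\lambda)$, and put
\[
\phi=\sum_{|\bi|=n}\phi_\bi\,\bar x_{i_1}\otimes\cdots\otimes\bar x_{i_n}.
\]
This is a multilinear form on $F^\times$, since each element of $F^\times$ is killed by almost all $\bar x_i$. If $\phi\neq0$, we call it a \emph{leading form} of $\lambda$, of type $(n,k)$. The leading forms of $r\in S$ are those of $r-1$. The one with $k=0$ is the usual Zassenhaus initial form.

Let $M$ be a torsion-free compact $\Lambda$-module with a filtration $M=M_0\supseteq\dots\supseteq M_{n+1}=0$ such that $S$ acts on $M_j/M_{j+1}$ by $\theta^j$. Then $m_\bi M\subseteq M_{|\bi|}$. So for $\lambda$ as above and $u\in M$,
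\begin{equation}\label{eq:eval}
p^{-k}\lambda u\equiv\sum_{|\bi|=n}\phi_\bi\,(x_{i_1}-1)\cdots(x_{i_n}-1)u\pmod{pM}.
\end{equation}

\begin{prop}\label{prop:galois}
Let $W\subseteq V$ be finite-dimensional. Let $\lambda\in\Lambda$ map to $0$ in $\Z_p[[G]]$, and let $\phi\in W^{\otimes n}$ be a leading form of $\lambda$. Then $\phi\in(\Sigma_W)$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:span} it suffices to show that $\phi$ annihilates each $P(b;w;t)$. Let $Z$ be the set of letters. Let $\Pi$ be the Galois group of the maximal pro-$p$ extension of $F_{sep}(y)$ unramified outside $Z\cup\{\infty\}$, and let $\Gamma$ be the group of the same extension over $F(y)$. Then $\Gamma/\Pi=G_F$. The group $\Pi$ is free pro-$p$ on generators $\gamma_a$ of inertia groups at the points $a\in Z$ \cite[XIII, 2.12]{SGA}. Let $\kappa_a\colon\Gamma\to\F_p$ be the Kummer character of $y-a$, and normalize the generators so that $\kappa_a(\gamma_c)=\delta_{ac}$. Put $e_a=\gamma_a-1$, and let $J$ be the augmentation ideal of $\Z_p[[\Pi]]$.

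Decomposition groups at $b$ and $t$ give sections $s_b,s_t\colon G_F\to\Gamma$. Let $G_F$ act linearly on $M=\Z_p[[\Pi]]/J^{n+1}$ by $g\cdot\gamma=s_b(g)\gamma s_t(g)^{-1}$.

Fix $g$ and put $\chi=\bar g$. For $c\in Z\cup\{t\}$ write $s_b(g)=\eta_cd_c$, with $\eta_c\in\Pi$ and $d_c$ in the decomposition group at $c$. For $a\neq c$ we have $\kappa_a(\eta_c)=\chi(b-a)-\chi(c-a)$. Thus $\eta_c\equiv1+h_b-h_c$ modulo $(p,J^2)$, up to a multiple of $e_c$ when $c\in Z$. Furthermore,
\[
g\cdot\gamma=s_b(g)\gamma s_b(g)^{-1}\eta_t,\qquad s_b(g)\gamma_cs_b(g)^{-1}=\eta_c\gamma_c^{\theta(g)}\eta_c^{-1}.
\]
So $g$ acts on $J^j/J^{j+1}$ by $\theta(g)^j$. In particular the action factors through $G$. Since $\binom{\theta(g)}2\equiv\chi(-1)\pmod p$, conjugation by $s_b(g)$ sends $e_c$ to $e_c+\partial_\chi(e_c)+[h_b,e_c]$ modulo $(p,J^3)$. Hence $g-1$ induces on the graded module of $M/pM$ the operator
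\[
u\mapsto\partial_\chi(u)+[h_b,u]+u(h_b-h_t)=N_\chi^{b,t}(u).
\]
Now \eqref{eq:eval} with $u=1$ gives $\sum\phi_\bi N_{\bar x_{i_1}}\cdots N_{\bar x_{i_n}}(1)=0$. The coefficient of $e_w$ in this sum is the value of $\phi$ on $P(b;w;t)$.
\end{proof}

Let $\mathfrak r(W)$ be the restricted ideal of the free restricted Lie algebra on $W$ generated by the local symbols in $W\otimes W$.

\begin{thm}\label{thm:main}
Let $W\subseteq V$ be finite-dimensional. A nonzero $\phi\in W^{\otimes n}$ is a leading form of some $r\in R$ if and only if $\phi\in\mathfrak r(W)$.
\end{thm}
\begin{proof}
Let $\phi$ be a leading form of $r\in R$, of type $(n,k)$. We first show that it is primitive. Since $x_im_\bi=m_{(i,\bi)}+\theta(x_i)^{|\bi|}m_\bi$, the group $S$ acts by $\theta^j$ on the $j$-th quotient of the filtration of $\Lambda$ by length of monomials. So \eqref{eq:eval} applies to $\Lambda\hat\otimes\Lambda$ modulo total length greater than $n$, with the diagonal action and $u=1\otimes1$. Its right side is the coproduct of $\phi$. Its left side is $\phi\otimes1+1\otimes\phi$, because $(r-1)\otimes(r-1)$ is divisible by $p^{k+1}$ in this module.

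Thus $\phi$ is a restricted Lie element. It lies in $(\Sigma_W)$ by Proposition~\ref{prop:galois}. A restricted Lie algebra embeds in its enveloping algebra, so Theorem~\ref{thm:symbols} gives $\phi\in\mathfrak r(W)$.

Conversely, by the Merkurjev--Suslin theorem \cite{MS}, the cup product induces an isomorphism $K_2(F)/p\simeq H^2(G,\F_p)$. Thus symbols are linear forms on $H^2(G,\F_p)$. The dual of this group is $R/R^p[R,S]$, and the value of $r$ on cup products is, up to sign, the quadratic part of $r-1$ modulo $p$ \cite[Chapter III, \S9]{NSW}. So every nonzero symbol is the Zassenhaus initial form of a relation. These initial forms, together with $0$, are the homogeneous elements of a restricted Lie ideal, which therefore contains $\mathfrak r(W)$.
\end{proof}

\begin{cor}\label{cor:MRT}
One has $c_i(r-1)=0$ for all $r\in R$ and $i\in I$. In particular the Main Theorem of \cite{MRT} holds.
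\end{cor}
\begin{proof}
Otherwise $r$ has a leading form $\phi$ of degree one, contrary to Theorem~\ref{thm:main} for $W=\F_p\phi$.

Let $x=x_i$. The map $D(g)=c_i(g-1)$ is the crossed homomorphism for $\theta$ with $D(x)=1$ and $D(T)=0$. If $p$ is odd or $\sqrt{-1}\in F$, then $v_p(D(x^{p^lu}))=l$. So a relation \eqref{eq:MRT} forces $v_p(D(s))=l$. In case (1), however, $D$ is a homomorphism modulo $p^{l+1}$, and so $p^{l+1}\mid D(s)$. In the other three cases $s\in TNS^{(l+2)}$, where $N$ is the closed normal subgroup generated by $[T,T]$. Now $D(ghg^{-1})=\theta(g)D(h)$ for $h\in\ker\theta$, so $D(N)=0$. Also $D(S^{(l+2)})\subseteq p^{l+1}\Z_p$ by \eqref{eq:madic}. Again $p^{l+1}\mid D(s)$.
\end{proof}

\begin{thm}\label{thm:frei}
Let $S_d$ be the closed subgroup generated by finitely many of the generators, say $x_1,\dots,x_d$, and let $W$ be its image in $V$. The following are equivalent.
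\begin{enumerate}
\item $W\otimes W$ contains no nonzero local symbol.
\item $S_d\cap RS_{(3)}=(S_d)_{(3)}$.
\item $S_d\cap RS_{(N)}=(S_d)_{(N)}$ and $S_d\cap RS^{(N)}=S_d^{(N)}$ for all $N$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (3) implies (2). A nonzero local symbol in $W\otimes W$ is the initial form of a relation, and also of an element of $S_d$. These two elements agree modulo $S_{(3)}$. So (2) implies (1).

Assume (1), so that $\mathfrak r(W)=0$. Recall that an element $g$ of a free pro-$p$ group lies in the $N$-th term of the $p$-descending central series if and only if $g-1\in\fm^N$ \cite{Ko}. Suppose that $wt\in R$, with $w\in S_d\setminus S_d^{(N)}$ and $t\in S^{(N)}$. Let $N'<N$ be maximal with $w-1\in\fm^{N'}$. By \eqref{eq:madic}, $w$ has a leading form $\phi$ of some type $(n,N'-n)$. It lies in $W^{\otimes n}$, because the expansion of $w$ involves only $x_1,\dots,x_d$. Since $wt-w\in\fm^{N'+1}$, it is also a leading form of $wt$. This contradicts Theorem~\ref{thm:main}. For the Zassenhaus filtration, use the leading form with $k=0$ in the same way.
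\end{proof}

The example in the introduction is the case $d=2$. Indeed, for odd $p$ the only possible nonzero symbols are the multiples of $[\bar x,\bar y]$, and $x^{p^lu}s\notin S_2^{(l+2)}$, as one sees by killing $y$.

\begin{cor}\label{cor:gr}
Let ${\rm gr}\,\F_p[[G]]$ be the graded algebra of the augmentation filtration.
\begin{enumerate}
\item The subalgebra generated by a finite-dimensional subspace $W$ of degree one is $Q(W)$.
\item Let $H\leq G$ be a finitely generated closed subgroup. If $H\cap G_{(n)}=H_{(n)}$ for $n=2,3$, then this holds for all $n$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) A nonzero tensor in $W^{\otimes n}$ which vanishes in ${\rm gr}\,\F_p[[G]]$ is a leading form of type $(n,0)$ of an element of the kernel of $\Lambda\to\Z_p[[G]]$. So it lies in $(\Sigma_W)$ by Proposition~\ref{prop:galois}. Conversely, $\Sigma_W$ vanishes there by the proof of Theorem~\ref{thm:main}.

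(2) By hypothesis $W=H/H_{(2)}$ embeds in $V$, and $\Sigma_W$ vanishes in $H_{(2)}/H_{(3)}$. So the injection in (1) factors through a surjection $Q(W)\to{\rm gr}\,\F_p[[H]]$. Hence ${\rm gr}\,\F_p[[H]]\to{\rm gr}\,\F_p[[G]]$ is injective, and so is each map $H_{(n)}/H_{(n+1)}\to G_{(n)}/G_{(n+1)}$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Leading forms of infinite rank need not be consequences of local symbols. Let $F$ be the unramified $\Z_\ell$-extension of $\Q_p(\zeta_p)$, where $\ell\neq p$. Between finite layers, restriction is injective on $H^1(\,\cdot\,,\F_p)$ and bijective on $H^2(\,\cdot\,,\F_p)$. So the symbols of $F$ are the multiples of one nondegenerate form on the infinite space $F^\times/(F^\times)^p$. This form is a leading form of a relation. All local symbols have finite rank, so they vanish. We do not know whether the weaker statement of Corollary~\ref{cor:gr}(1) has an analogue for all closed subspaces $W$ of infinite dimension.
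\end{rmk}

Theorem~\ref{thm:main}, Corollary~\ref{cor:MRT} and Theorem~\ref{thm:frei} together give the following statement.

\begin{mainthm}
Let $p$ be any prime, let $F$ be any field containing $\zeta_p$, and let $G_F(p)=S/R$ be a minimal presentation.
\begin{enumerate}
\item Let $W\subseteq S/S^{(2)}$ be finite-dimensional. The leading forms of relations which lie in $\T(W)$ are exactly the nonzero homogeneous elements of the restricted Lie ideal $\mathfrak r(W)$ generated by the tame and Hilbert symbols in $W\otimes W$.
\item In particular, no relation has a leading form of degree one. If $p$ is odd or $\sqrt{-1}\in F$, this excludes the relations \eqref{eq:MRT} in all four cases.
\item Suppose that $wt\in R$, where $w\in S_d\setminus S_d^{(N)}$ and $t\in S^{(N)}$ for some $N$. Then $x_1,\dots,x_d$ satisfy a relation modulo $S_{(3)}$ whose quadratic part is a nonzero tame or Hilbert symbol. The same holds with the Zassenhaus filtration in place of the $p$-descending central series.
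\end{enumerate}
\end{mainthm}

\begin{thebibliography}{MPQT}
\bibitem[AI]{AI} G. Anderson and Y. Ihara, \emph{Pro-$l$ branched coverings of $\mathbf P^1$ and higher circular $l$-units}, Ann. of Math. 128 (1988).
\bibitem[AEJ]{AEJ} J. Arason, R. Elman and B. Jacob, \emph{Rigid elements, valuations, and realization of Witt rings}, J. Algebra 110 (1987).
\bibitem[Bl]{Bl} S. Blumer, \emph{Kurosh theorem for certain Koszul Lie algebras}, J. Algebra 614 (2023).
\bibitem[CEM]{CEM} S. Chebolu, I. Efrat and J. Min\'a\v c, \emph{Quotients of absolute Galois groups which determine the entire Galois cohomology}, Math. Ann. 352 (2012).
\bibitem[EQ]{EQ} I. Efrat and C. Quadrelli, \emph{The Kummerian property and maximal pro-$p$ Galois groups}, J. Algebra 525 (2019); arXiv:1707.07018.
\bibitem[EP]{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.
\bibitem[FV]{FV} I. Fesenko and S. Vostokov, \emph{Local fields and their extensions}, 2nd ed., Amer. Math. Soc., 2002.
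\bibitem[Go]{Go} A. B. Goncharov, \emph{Galois symmetries of fundamental groupoids and noncommutative geometry}, Duke Math. J. 128 (2005).
\bibitem[HJ]{HJ} A. W. Hales and R. I. Jewett, \emph{Regularity and positional games}, Trans. Amer. Math. Soc. 106 (1963).
\bibitem[Jo]{Jo} W. Johnson, \emph{Dp-finite fields V: topological fields of finite weight}, preprint, 2020.
\bibitem[Ko]{Ko} H. Koch, \emph{\"Uber die Faktorgruppen einer absteigenden Zentralreihe}, Math. Nachr. 22 (1960).
\bibitem[KRS]{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{Mixed Tate motives over number fields}, arXiv:2608.26392.
\bibitem[Lab]{Lab} J. Labute, \emph{Classification of Demushkin groups}, Canad. J. Math. 19 (1967).
\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem[MM]{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).
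\bibitem[MPPT]{MPPT} J. Min\'a\v c, M. Palaisti, F. W. Pasini and N. D. T\^an, \emph{Enhanced Koszul properties in Galois cohomology}, Res. Math. Sci. 7 (2020).
\bibitem[MPQT]{MPQT} J. Min\'a\v c, F. W. Pasini, C. Quadrelli and N. D. T\^an, \emph{Koszul algebras and quadratic duals in Galois cohomology}, Adv. Math. 380 (2021).
\bibitem[MRT]{MRT} J. Min\'a\v c, M. Rogelstad and N. D. T\^an, \emph{Relations in the maximal pro-$p$ quotients of absolute Galois groups}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[PZ]{PZ} A. Prestel and M. Ziegler, \emph{Model-theoretic methods in the theory of topological fields}, J. Reine Angew. Math. 299/300 (1978).
\bibitem[Ps]{Ps} P. Pstr\k{a}gowski, \emph{The Elementary Type Conjecture is true}, arXiv:2612.34634.
\bibitem[SGA1]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.
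\bibitem[To]{To} A. Topaz, \emph{Commuting-liftable subgroups of Galois groups II}, J. Reine Angew. Math. 730 (2017).
\bibitem[Tu]{Tu} G. Turnwald, \emph{Multiplicative subgroups of finite index in a division ring}, Proc. Amer. Math. Soc. 120 (1994).
\bibitem[Wo]{Wo} Z. Wojtkowiak, \emph{On $l$-adic iterated integrals, I}, Nagoya Math. J. 176 (2004).
\end{thebibliography}
\end{document}
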